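\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\usepackage[british]{babel}
\usepackage[a4paper, margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\title{Asymptotic percolation threshold of high-dimensional random forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Pr{\mathbf{P}}
\def\E{\mathbf{E}}
\def\Z{\mathbb{Z}}
\def\Poisson{\mathsf{Poisson}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\eps{\varepsilon}
\def\Es{\mathrm{Es}}
\def\conn{\leftrightarrow}
\def\nconn{\nleftrightarrow}

\begin{document}
\maketitle

\begin{abstract}
We show that the percolation threshold of the arboreal gas on $\Z^d$ is
asymptotic to $1/(2d)$ as $d \to \infty$, for all boundary conditions.
In particular, the uniform random forest has an infinite tree when $d$ is large.
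Above the threshold we find the asymptotic density of the infinite trees, and the
asymptotic degree distribution in terms of $\Poisson(1)$ probabilities.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

The arboreal gas with parameter $\beta > 0$ on a finite graph is the random
acyclic set of edges $F$ chosen with probability proportional to $\beta^{|F|}$.
When $\beta = 1$, it is uniform among all forests. By an \emph{arboreal gas on $\Z^d$}
we mean any weak limit $\mu$ of these measures, with arbitrary boundary conditions;
Section \ref{sec:background} has the details. Let $T_o$ be the tree containing
the origin, and put $\lambda = 2d\beta$. If $\lambda \le 1$, comparison with bond
percolation shows that all trees are finite. Our main result says that this bound
is asymptotically sharp, and describes the forest beyond it.

\begin{theorem}
\label{thm:main}
For every $\eps > 0$ there is $d_0$ such that the following holds.
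Let $d \ge d_0$, and let $\mu$ be an arboreal gas on $\Z^d$ with
$\lambda = 2d\beta \ge 1 + \eps$.

(i) There is an infinite tree $\mu$-almost surely. In particular, this is the case
for $\beta = 1$ in all sufficiently high dimensions.

(ii) If $\mu$ is translation invariant, then as $d \to \infty$, uniformly in
$\lambda \ge 1+\eps$ and in $\mu$,
\begin{equation}
\label{e:density}
  \mu[\, |T_o| = \infty \,] = 1 - \frac{1}{\lambda} + o(1).
\end{equation}
If in addition $\lambda$ stays bounded, then for all $i \ge 0$,
\begin{equation}
\label{e:degree}
  \mu[\deg_F(o) = i]
  = \frac{1}{\lambda}\, \frac{e^{-1}}{i!}
    + \Big(1 - \frac{1}{\lambda}\Big) \frac{i\, e^{-1}}{i!} + o(1).
\end{equation}
\end{theorem}

It is not known whether percolation is monotone in $\beta$ for this model. The theorem
shows that the infimum of the percolating values of $\beta$ and the supremum of the
non-percolating values are both $(1+o(1))/(2d)$. This is the counterpart for forests
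of Kesten's theorem \cite{Kesten} that $p_c(\Z^d) \sim 1/(2d)$.
We also show that, under any boundary condition, a large box is very likely to
contain exactly one macroscopic tree (Lemma \ref{lem:cubes}).

Formula \eqref{e:degree} is a mixture of $\Poisson(1)$ and $1 + \Poisson(1)$. The
second law is the limiting degree distribution of the uniform spanning forest, found by
Aldous \cite{Aldous}. J\'arai and Sun \cite{JS} obtained $\Poisson(1)$ asymptotics for
sandpile heights by passing to a uniform spanning tree, and controlling the set of
vertices whose path to the root goes through a given vertex by means of Wilson's
algorithm and the escape probabilities of its random walks. Our proof uses similar tools. Given
its vertex set, each tree of the arboreal gas is a uniform spanning tree, and we use
Wilson's algorithm to show that few of its vertices have many descendants. Joining two
large trees would create such a vertex, so two large trees rarely coexist.
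The new difficulty is that the walks run on a random subgraph of unknown geometry.

What was previously known about the phase transition is as follows.
On the complete graph with $n$ vertices it occurs at $\beta = 1/n$; see
\L uczak and Pittel \cite{LP92} and Martin and Yeo \cite{MY}. Wired regular trees
were treated by Easo \cite{Easo} and by Ray and Xiao \cite{RX}.
Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} ruled out percolation on $\Z^2$.
For $d \ge 3$ a transition was seen in simulations \cite{DGS}.
The result closest to ours is due to Bauerschmidt, Crawford and Helmuth \cite{BCH}.
By a renormalisation group analysis, they proved percolation in every $d \ge 3$ for
limits along suitable tori, provided that $\beta$ exceeds a large constant $\beta_0(d)$.
To our knowledge, neither the order of the threshold for large $d$, nor percolation at
$\beta = 1$ in any dimension, had been established.
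Halberstam and Hutchcroft \cite{HH} used the spanning tree description of the trees to
prove that translation invariant measures have at most one infinite tree when
$d \le 4$. Our argument does not reach low dimensions, and does not determine the
number of infinite trees.

\subsection{Definitions and background}
\label{sec:background}

Let $\Pr_G$, or just $\Pr$, be the law of the arboreal gas on a finite multigraph $G$.
Isolated vertices count as trees. We write $T_x$ for the vertex set of the tree of $x$,
and $x \conn y$ if $T_x = T_y$. The subgraph induced by a vertex set $A$ is $G[A]$, and
$G - A$ is the subgraph induced by its complement. The \emph{density} of a tree $T$ in
a set $\Lambda$ is $|T \cap \Lambda|/|\Lambda|$.

We say that $G$ \emph{contains} a box $\Lambda \subset \Z^d$, if $\Lambda$ with its nearest
neighbour edges is a subgraph of $G$, and all vertices of $\Lambda$ have degree at most
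$2d$ in $G$. Nothing is assumed about the rest of $G$. An arboreal gas on $\Z^d$ is a weak
limit of measures $\Pr_{G_j}$, where $G_j$ contains a box $\Lambda_j$ and
$\Lambda_j \uparrow \Z^d$. This covers free, wired and periodic boundary conditions.
The periodic ones give translation invariant limits.

The following properties are immediate from the definition.
\begin{itemize}
\item[(P1)] Given their vertex sets, the trees are independent uniform spanning trees
of the induced subgraphs.
\item[(P2)] Given $T_x = A$ and $T_y = B$, the rest of $F$ has law $\Pr_{G - (A \cup B)}$.
\item[(P3)] For an edge $xy$ we have $\Pr[xy \in F] = \beta\, \Pr[x \nconn y]$.
\item[(P4)] Given all other edges, an edge is present with probability at most
$\beta/(1+\beta)$. Hence $F$ is dominated by bond percolation with this parameter.
\end{itemize}

We need one deeper fact, proved by Br\"and\'en and Huh \cite{BH} and by Anari, Liu,
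Oveis Gharan and Vinzant \cite{ALOV}. For a graph with $M$ edges, the polynomial
$\sum_F w_0^{M - |F|} \prod_{e \in F} w_e$, summed over forests, is Lorentzian.
This property is preserved by linear substitutions with non-negative coefficients. In two
variables it means that the coefficients are ultra log-concave without internal zeros
\cite{BH}. To apply this, add some auxiliary edges to $G$. Let $a_l$ be the
$\Pr_G$-expected number of sets $I$ of $l$ auxiliary edges such that $F \cup I$ is acyclic.
Substitute $w_e = \beta w_0$ on the edges of $G$, and $w_e = w$ on the auxiliary edges.
We see that $(a_l)$ is ultra log-concave with $a_0 = 1$, and therefore
\begin{equation}
\label{e:mason}
  l!\, a_l \le a_1^l, \quad l \ge 1.
\end{equation}

\subsection{Wilson's method}

Let $H$ be a finite connected multigraph and $Y$ a non-empty set of vertices.
Let $\cT_Y$ be the uniform spanning tree of the graph in which $Y$ is identified
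to a single root. Wilson's algorithm \cite{Wilson} builds $\cT_Y$ starting from $Y$.
It goes through the vertices in any order, runs a simple random walk from each until the
part already built is hit, and adds the chronological loop-erasure of that walk.
We call these loop-erasures \emph{branches}. Let $\pi(z)$ be the path in $\cT_Y$ from
$z$ to $Y$, and let
\begin{equation*}
  W(x) = \{ z : x \in \pi(z) \}.
\end{equation*}

Write $R_H$ for effective resistance with unit conductances. We use three standard facts;
see \cite[Chapters 4 and 10]{LP}. First, the expected total number of visits to
$x \notin Y$ by the walks, before $x$ is added to the tree, is $\deg_H(x) R_H(x,Y)$.
Second, $R_H(x,y)$ is the number of two-component spanning forests separating $x$ from $y$,
divided by the number of spanning trees. Third, by the theorem of Feder and Mihail \cite{FM},
$\cT_Y$ can be coupled with the uniform spanning tree $\cT$ of $H$ so that
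$\cT_Y \subset \cT$. Then $\cT \setminus \cT_Y$ has $|Y| - 1$ edges.

\section{Proof of the main theorem}

From now on $\eps$ is fixed, $\lambda \ge 1 + \eps$, and $d$ is large in terms of $\eps$.
Positive constants $c, C$ depend only on $\eps$, and may change from line to line.
All estimates are uniform in $\beta$ and $G$. Distances in $\Z^d$ are $\ell^1$ distances
unless stated otherwise. We put
\begin{equation*}
  k = \lfloor d^{3/5} \rfloor, \qquad g_l = (1 + 1/\beta)^l - 1.
\end{equation*}
Since $1/\beta \le 2d$, we have
\begin{equation}
\label{e:gl}
  (1+\beta)\, g_l \le l\, (1 + 1/\beta)^l \le d^{Cl}, \quad l \ge 1.
\end{equation}

\subsection{Preliminary}

Let $E$ be a set of edges, at least one of which joins different trees of $F$.
By \emph{gluing along $E$} we mean adding the edges of $E$ to $F$ in a fixed order,
skipping those that would close a cycle. The result is a forest $F' \supsetneq F$ with the
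same components as $F \cup E$.

\begin{lemma}
\label{lem:glue}
(i) Let $|E| \le l$, let $\cE$ be a set of forests that can be glued along $E$, and let
$\cE'$ be the set of resulting forests. Then $\Pr[\cE] \le g_l \Pr[\cE']$.

(ii) For all vertices $x, y$ we have
$\E[ R_{G[T_y]}(x,y);\, x \conn y ] \le \beta$.
\end{lemma}

\begin{proof}
(i) A preimage of $F'$ arises by removing $j \ge 1$ edges of $E$, and has
probability $\beta^{-j} \Pr[F']$. Now sum over the removed set.

(ii) We may assume $x \ne y$. Fix a set $A \ni x, y$ with $G[A]$ connected. By the
formula for resistance in terms of forests,
\begin{equation*}
  R_{G[A]}(x,y)\, \Pr[T_y = A] = \beta\, \Pr[x \nconn y,\ T_x \cup T_y = A].
\end{equation*}
Summing over $A$ gives the claim.
\end{proof}

\begin{lemma}
\label{lem:lc}
Let $X$ be a set of $N$ vertices, and let $N_1, N_2, \dots$ be the sizes of its
intersections with the trees of $F$.

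(i) Let $a, \delta \in (0,1)$, and assume $\E \sum_i N_i^2 \ge a N^2$. With probability
at least $1 - 2\exp(-a^2/(125\delta))$, the trees of density at least $\delta$ in $X$
cover at least $aN/4$ vertices of $X$.

(ii) We have $\mathrm{Var} \big( \sum_{i<j} N_i N_j \big) \le \E \sum_{i<j} N_i^2 N_j^2$.
\end{lemma}

\begin{proof}
Use \eqref{e:mason} with one auxiliary edge for each pair of vertices of $X$.
With $S = \sum_{i<j} N_i N_j$, we have $a_1 = \E S$ and
$2 a_2 = \E [ S^2 - \sum_{i<j} N_i^2 N_j^2 ]$. This gives (ii).

In (i) we have $a_1 \le (1-a) N^2/2$. Let $l = \lfloor a/(50\delta) \rfloor$. We may assume
$l \ge 1$, as the bound is trivial otherwise. Let $p$ be the probability that the trees of
density less than $\delta$ cover more than $(1 - a/4)N$ vertices of $X$. On this event,
choose $l$ auxiliary edges in succession, each joining two such trees that have not been used
before. At each step the number of choices is at least
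\begin{equation*}
  \frac{N^2}{2} \big( (1 - a/4 - 2l\delta)^2 - \delta \big) \ge \frac{N^2}{2} (1 - 0.6a).
\end{equation*}
Thus \eqref{e:mason} gives $p\, (1 - 0.6a)^l \le (1-a)^l$. Hence
$p \le (1 - 0.4a)^l$, which implies (i).
\end{proof}

The \emph{$j$-core} of a finite set $U \subset \Z^d$ is what remains after repeatedly
deleting vertices that have fewer than $4j$ remaining neighbours.

\begin{lemma}
\label{lem:lattice}
(i) The set $U$ spans at most $4j|U|$ more lattice edges than its $j$-core. From any vertex
of the $j$-core, at least $2^j$ vertices can be reached by paths of length $j$ in the core.
In particular, if $|U| < 2^j$, then $U$ spans at most $4j|U|$ edges.

(ii) Let $\Lambda$ be a box with sides at most $L$, and let $U \subset \Lambda$ have density
$\delta$. The vertices at distance more than $k$ from $U$ have density at most
$\delta^{-1} \exp(-k^2/(L^2 d))$ in $\Lambda$.
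\end{lemma}

\begin{proof}
(i) Each deletion removes fewer than $4j$ edges. From a vertex of the core there are at least
$(2j)^j$ paths of length $j$ in the core that change a new coordinate at every step.
At most $j!$ of them share an endpoint, and $(2j)^j/j! \ge 2^j$.

(ii) Let $f$ be the distance of a uniform point of $\Lambda$ from $U$. The bounded
differences inequality \cite{McD} bounds both $\Pr[f \le \E f - t]$ and $\Pr[f \ge \E f + t]$
by $\exp(-2t^2/(L^2 d))$ for $t \ge 0$. Hence $\Pr[f = 0] \Pr[f > k] \le \exp(-k^2/(L^2 d))$.
\end{proof}

\subsection{Upper bounds on the number of cut vertices}

The next lemma is where Wilson's method enters. It requires no information on the graph
other than degrees and resistances. The division according to escape probabilities is
adapted from Lawler's lower bound on the amount erased from a random walk
\cite[Chapter 7]{Lawler}.

\begin{lemma}
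\label{lem:wilson}
Let $H$ be connected, let $X$ be a set of vertices of degree at most $2d$, and let
$X' \subset X \setminus Y$. For $m \ge 1$, in the tree $\cT_Y$ we have
\begin{equation*}
  \E \big| \{ x \in X' : |W(x) \cap X| \ge m \} \big|
  \le C d\, m^{-1/4} \Big( |X| + \sum_{x \in X'} R_H(x,Y) \Big).
\end{equation*}
\end{lemma}

\begin{proof}
Select each vertex of $X$ with probability $1/m$, independently, and begin Wilson's algorithm
with the selected vertices. Let $\cS$ be the set of vertices added by their branches.
The selection is independent of $\cT_Y$, and $x \in X'$ belongs to $\cS$ if $W(x)$ contains a
selected vertex. So the expectation in the lemma is at most $2\, \E |\cS \cap X'|$.

Order $\cS$ branch by branch, and along each branch from its starting point. Let $\cS_x$
consist of $x$ and the vertices before it. Put $t = \lceil m^{3/4} \rceil$.
For $x \in \cS \cap X$, let $\Es(x)$ be the probability that an independent walk from $x$
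makes $t$ further visits to $X$ before it hits $Y \cup \cS_x$ at a positive time.
We divide $\cS \cap X'$ into three classes.

The first class consists of the vertices that are followed by fewer than $t$ vertices of $X$
among those added by their branch. Each branch has at most $t$ of them, so their expected
number is at most $t|X|/m$.

The second class consists of the other vertices with $\Es(x) < m^{-1/4}$. Consider the last
visit to such an $x$ by the walk that generates its branch. At that time, the part of the tree
already built and the current loop-erased path together have vertex set $Y \cup \cS_x$.
The walk then makes $t$ visits to $X$ without hitting this set. Given the history of the
algorithm, this had probability less than $m^{-1/4}$. Applying the Markov property at every
visit to $X'$, we find that the expected size of the class is at most $m^{-1/4}$ times
the expected number of these visits. This is at most
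$2d\, m^{-1/4} \sum_{x \in X'} R_H(x,Y)$.

The remaining vertices have $\Es(x) \ge m^{-1/4}$. Fix the ordered set $\cS$. Simple random
walk on $H$, observed at its visits to $X$, is reversible with respect to the degrees.
Let $(Z_i)_{i \in \Z}$ be its stationary version. Let $D_i$ be the event that
$Z_i \in \cS$ and $Z_j \notin \cS_{Z_i}$ whenever $0 < |j - i| \le t$. The events
$D_0, \dots, D_t$ are disjoint, because two vertices cannot each come strictly after the other.
Given $Z_0$, the past and the future are independent copies of the chain. Hence
\begin{equation*}
  \frac{1}{t} \ge \Pr[D_0] \ge \frac{1}{2d|X|} \sum_{x \in \cS \cap X} \Es(x)^2.
\end{equation*}
So the third class has at most $2d|X| m^{1/2}/t$ elements. Adding the three bounds
proves the lemma.
\end{proof}

Let $G$ contain a box $\Lambda$ with $n$ vertices. We call $x \in \Lambda$ an
\emph{$(m,m')$-cut vertex}, if removing some edge of $F$ at $x$ splits $T_x$ into a piece that
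contains $x$ and at least $m$ vertices of $\Lambda$, and a piece that contains at least $m'$
vertices of $\Lambda$. We call an $(m,m)$-cut vertex \emph{rich}, if at least $m$ vertices of
$\Lambda$ are within distance $d$ of it in the graph $G[T_x]$.

\begin{lemma}
\label{lem:cut}
Let $m, m' \ge 4$.

(i) The expected number of $(m,m')$-cut vertices is at most
$C d (1+\beta)\, \dfrac{n^2}{m'}\, m^{-1/4}$.

(ii) The expected number of rich $(m,m)$-cut vertices is at most $C d^2 n\, m^{-1/16}$.
\end{lemma}

\begin{proof}
(i) Fix $y \in \Lambda$ and condition on $T_y$. By (P1), we can apply Lemma \ref{lem:wilson}
with $H = G[T_y]$, $Y = \{y\}$, $X = \Lambda \cap T_y$ and $X' = X \setminus \{y\}$.
Average over $T_y$ using Lemma \ref{lem:glue}(ii). The expected number of $x \in X'$ with
$|W(x) \cap \Lambda| \ge m$ is then at most $Cd(1+\beta) n\, m^{-1/4}$. Now sum over $y$.
Every $(m,m')$-cut vertex is counted at least $m'$ times.

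(ii) Condition on the vertex sets of the trees. Let $H$ be the graph induced by one of them,
let $\cT$ be its tree, and let $X$ be the set of its vertices in $\Lambda$. Form $Y$ by keeping each
vertex of $X$ with probability $m^{-1/2}$, independently. For a rich cut vertex $x$, with
probability at least $1 - 3e^{-\sqrt{m}} \ge 1/2$ the set $Y$ meets both pieces, as well as the
ball of radius $d$ around $x$. In that case $R_H(x,Y) \le d$, and $x$ lies on the path in $\cT$
between two distinct vertices of $Y$. It is enough to count the vertices of $X$ with these two
properties.

Given $Y \ne \emptyset$, use the coupling $\cT_Y \subset \cT$. A path in $\cT$ between distinct
vertices of $Y$ is covered by the paths $\pi(z)$, where $z$ ranges over the at most $2|Y|$ endpoints
of edges in $\cT \setminus \cT_Y$. Each $\pi(z)$ has at most $m^{1/4}$ vertices $x \in X$ with
$|W(x) \cap X| < m^{1/4}$. The other vertices to be counted lie in $Y$, or are bounded by
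Lemma \ref{lem:wilson} with $X' = \{ x \in X \setminus Y : R_H(x,Y) \le d \}$ and with $m^{1/4}$
in place of $m$. The expected total is at most
\begin{equation*}
  (2 m^{1/4} + 1)\, \E|Y| + C d^2 m^{-1/16} |X| \le C d^2 m^{-1/16} |X|.
\end{equation*}
Summing over the trees completes the proof.
\end{proof}

Suppose that gluing along $E$ joins two trees $A$ and $B$. Then some added edge lies on the
path of $F'$ between them, and removing it leaves $A$ and $B$ in different pieces.
This is how cut vertices will arise.

\begin{lemma}
\label{lem:near}
Let $m, m' \ge 4$. Count the vertices $v \in \Lambda$ such that $|T_v \cap \Lambda| \ge m$, and some
$v' \in \Lambda \setminus T_v$ within distance $k$ of $v$ has $|T_{v'} \cap \Lambda| \ge m'$.

(i) Their expected number is at most $d^{Ck} (n^2/m')\, m^{-1/4}$.

(ii) Let $m = m' = 2^j$ with $j \le d/2$. The expected number of such $v$ that belong to the
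$j$-core of $T_v \cap \Lambda$ is at most $d^{Ck} n\, 2^{-j/16}$.
\end{lemma}

\begin{proof}
Fix a lattice path $\gamma$ in $\Lambda$ of length at most $k$, and consider the event that its
endpoints $v, v'$ are as described. Gluing along $\gamma$ produces an $(m,m')$-cut vertex on $\gamma$.
In case (ii) this vertex is rich, by Lemma \ref{lem:lattice}(i), since all of $\gamma$ now lies
in one tree and $k + j \le d$. Apply Lemma \ref{lem:glue}(i) and sum over $\gamma$. Each vertex
lies on at most $d^{Ck}$ of these paths, so Lemma \ref{lem:cut} and \eqref{e:gl} give both bounds.
\end{proof}

\subsection{Lower bounds in boxes of bounded side}

We first find a macroscopic tree in a box whose side does not depend on $d$. As in the work of
Ajtai, Koml\'os and Szemer\'edi \cite{AKS} on the hypercube, we produce many large components,
and use isoperimetry to merge them. Lemma \ref{lem:near} takes the place of sprinkling.

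\begin{lemma}
\label{lem:seed}
There are an integer $b \ge 2$ and $a \in (0,1)$, depending only on $\eps$, such that if $G$
contains a box $\Lambda$ of side $b$, then
$\E \sum_T |T \cap \Lambda|^2 \ge a |\Lambda|^2$, where the sum is over the trees.
\end{lemma}

\begin{proof}
Let $n = b^d$. Let $\alpha$ be the average of $\Pr[x \conn y]$ over the $nd(1 - 1/b)$ lattice
edges $xy$ of $\Lambda$. By (P3), the expected number of these edges that belong to $F$ is
$\frac{1}{2} n \lambda (1 - 1/b)(1 - \alpha)$. It is at most $n$, so
$(1 - 1/b)(1-\alpha) \le 1/2$ when $\lambda \ge 4$.

Now let $\lambda \le 4$. In the coupling of (P4), the number of these edges is at most $n$ minus the
number of percolation clusters in $\Lambda$. The size of the cluster of a vertex is dominated by that
of a branching process with $\mathsf{Binom}(2d,\beta)$ offspring. So the expected number of clusters is
at least $n(u(\lambda) - o(1))$, where $u(\lambda)$ is the mean reciprocal size of a branching process
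with $\Poisson(\lambda)$ offspring. In terms of its survival probability $\zeta(\lambda)$, the classical
formula \cite{ER} is
\begin{equation*}
  u(\lambda) = 1 - \frac{1}{2} \int_0^\lambda (1 - \zeta(t)^2)\, dt.
\end{equation*}
Since $\zeta(t) > 0$ for $t > 1$, we obtain $(1 - 1/b)(1 - \alpha) \le 1 - c$ in both cases, with $c$
independent of $b$. We can therefore fix $b$ so that $\alpha \ge \alpha_0$, for a constant $\alpha_0 > 0$.

Let $j = \lfloor \alpha_0 d/32 \rfloor$, and let $\Theta$ be the union of the $j$-cores of the sets
$T \cap \Lambda$. By Lemma \ref{lem:lattice}(i), at most $4jn + d|\Theta|$ lattice edges of $\Lambda$ have
both ends in the same tree. The expected number of such edges is at least $\alpha_0 nd/2$. Hence
$\E|\Theta| \ge \alpha_0 n/4$, and $|\Theta| \ge \alpha_0 n/8$ with probability at least $\alpha_0/8$.

Suppose that this occurs, and that no tree contains a third of $\Theta$. Then the trees can be divided into
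two groups, each containing at least a third of $\Theta$. By Lemma \ref{lem:lattice}(ii), at least
$\alpha_0 n/48$ vertices of $\Theta$ in the first group are within distance $k$ of a vertex of $\Theta$ in
the second. Every tree meeting $\Theta$ has at least $2^j$ vertices in $\Lambda$. So by
Lemma \ref{lem:near}(ii) and Markov's inequality, this situation has probability at most
$C d^{Ck} 2^{-j/16} = o(1)$. Thus with probability at least $\alpha_0/16$, some tree has density at least
$\alpha_0/24$ in $\Lambda$.
\end{proof}

Partition $\Z^d$ into the translates of $\{1, \dots, b\}^d$ by $b\Z^d$, which we call \emph{tiles}.
The union of two tiles sharing a face is a \emph{domino}. Put $\delta_0 = \exp(-d^{1/10})$.
A tile is \emph{good}, if one tree has density at least $a/4$ in it, and all other trees have density less
than $\delta_0$. That tree is the \emph{giant} of the tile.

\begin{lemma}
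\label{lem:tiles}
A tile contained in $G$ is good with probability at least $1 - e^{-cd}$. If $G$ contains a domino, then with
probability at least $1 - e^{-cd}$ both its tiles are good and have the same giant.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:seed} and \ref{lem:lc}(i), with probability at least $1 - e^{-d}$ the trees of density at least
$\delta_0$ cover at least a fraction $a/4$ of a given tile. It remains to show that a tile or domino $\Lambda$ is unlikely to
meet two different trees in at least $m = \delta_0 b^d$ vertices each. Suppose that it does. By
Lemma \ref{lem:lattice}(ii), at least $m/2$ vertices of the first tree in $\Lambda$ are within distance $k$ of
a vertex of the second in $\Lambda$. By Lemma \ref{lem:near}(i), this has probability at most
$C d^{Ck} \delta_0^{-2} m^{-1/4} \le e^{-cd}$.
\end{proof}

\subsection{Lower bounds in large boxes}

An \emph{$s$-cube} is a cube made of $s^d$ tiles. Let $a_* = a^2/128$. For $s \ge d$, we call an $s$-cube
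\emph{good}, if one tree has density at least $a_*$ in it, and all other trees have density less than $1/s$.
Again, that tree is its giant.

\begin{lemma}
\label{lem:cubes}
For all $s \ge d$, an $s$-cube contained in $G$ is good with probability at least $1 - s^{-200}$.
\end{lemma}

\begin{proof}
We use induction on $s$, for all graphs $G$ at once. Let $\kappa \ge 100$ be a constant, to be fixed in Step 4.

\emph{Step 1: the range $d \le s \le d^\kappa$.} Fix a tile $\tau$ in the cube. Any other tile is joined to
$\tau$ by a chain of at most $ds$ dominoes. By Lemma \ref{lem:tiles} and Markov's inequality, with probability
at least $1 - 3ds^2 e^{-cd} \ge 1 - s^{-200}$, the tile $\tau$ is good, and all but a fraction $1/(2s)$ of
the tiles are good with the same giant as $\tau$. Every other tree then has density at most
$1/(2s) + \delta_0 < 1/s$. So the cube is good, and its giant is that of $\tau$.

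\emph{Step 2: chains of cubes.} From now on let $s > d^\kappa$, and assume the lemma for smaller values.
Let $r \ge d$. Two good $r$-cubes that differ by a shift of one tile have the same giant, since
$a_* - 1/r \ge 1/r$. So do a good $r$-cube and a good $(r+1)$-cube containing it, since the ratio of their volumes
is at most $e$. Let $\tau$ be a tile in an $r$-cube $Q$ contained in $G$, with $d \le r < s$. Take nested cubes
of sizes $d, d+1, \dots, r$ between $\tau$ and $Q$. Step 1 and the induction hypothesis give
\begin{equation}
\label{e:cone}
  \Pr[ \text{$\tau$ and $Q$ are good and have the same giant} ] \ge 1 - d^{-100}.
\end{equation}

For $2 \le \sigma \le s$, put $r(\sigma) = 1$ if $\sigma \le d^\kappa$, and
$r(\sigma) = \lceil \sigma^{1/100} \rceil$ otherwise. A \emph{chain} is a sequence of at most $d\sigma$
cubes of size $r(\sigma)$, in which consecutive cubes are equal or differ by a shift of one tile.
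Let $\tau$ be a tile in its first cube, and $\tau'$ a tile in its last. In any graph that contains each cube of
the chain, and the union of any two consecutive ones, we have
\begin{equation}
\label{e:chain}
  \Pr[ \text{$\tau$ and $\tau'$ are good and have the same giant} ] \ge 1/2.
\end{equation}
Indeed, the failure probability is at most $d\sigma e^{-cd}$ if $r(\sigma) = 1$, and at most
$2d^{-100} + d\sigma \cdot \sigma^{-2}$ otherwise.

Let $x, y$ be vertices of a $\sigma$-cube $Q$, and write $r = r(\sigma)$. Move from the tile of $x$ to the tile of $y$
by adjusting the coordinates one at a time, in their natural order. Let $\Gamma(x,y)$ be the union of the tiles
of $Q$ within $\ell^\infty$-distance $r$ of this path, measured in tiles. Index the tiles of $Q$ by
$\{1, \dots, \sigma\}^d$, and assign to a tile $z$ of the path the $r$-cube whose lowest corner is
$(\min\{z_i, \sigma - r + 1\})_{i \le d}$. This gives a chain $Q_0 \ni x, Q_1, \dots, Q_J \ni y$ inside $\Gamma(x,y)$.

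\emph{Step 3: linking two given trees.} Let $G$ contain $Q$, and let $A \ni x$ and $B \ni y$ be disjoint vertex sets.
We claim that with probability at least $1/2$ under $\Pr_{G - (A \cup B)}$, the following holds:
\begin{equation}
\label{e:link}
  \parbox{11cm}{there are dominoes $D, D' \subset \Gamma(x,y)$ and a set $U$, which is either $A$ or a tree of the forest,
  such that $D$ meets both $A$ and $U$, and $D'$ meets both $U$ and $B$.}
\end{equation}
We use induction on $\sigma \le s$. Let $Q_{i'}$ be the first cube of the chain that meets $B$, and let
$i \le i'$ be the largest index such that $Q_i$ meets $A$.

Suppose $i' \le i + 1$. If $r = 1$, then $A$ and $B$ meet a common domino, and we take $U = A$.
If $r > 1$, they meet a common $(r+1)$-cube inside $\Gamma(x,y)$. Since $r + 1 < \sigma$, we can apply the claim
in that cube.

Suppose $i' > i+1$. Then the chain $Q_{i+1}, \dots, Q_{i'-1}$ avoids $A \cup B$. The cube $Q_{i+1}$ has a tile $\tau$
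adjacent to a tile of $Q_i$ that meets $A$. Likewise, $Q_{i'-1}$ has a tile $\tau'$ adjacent to a tile of $Q_{i'}$
that meets $B$. Apply \eqref{e:chain} in the graph $G - (A \cup B)$, and take for $U$ the common giant of
$\tau$ and $\tau'$. This proves the claim.

\emph{Step 4: uniqueness.} Let $\Lambda$ be an $s$-cube contained in $G$, and put $n = (sb)^d$, $r = r(s)$ and
\begin{equation*}
  V = ds\, ((2r+1) b)^d \le d^{Cd} s^{1 + d/100}.
\end{equation*}
Then $|\Gamma(x,y)| \le V$. For independent uniform $x, y \in \Lambda$, the path of Step 2 visits any given tile with
probability at most $d s^{1-d}$. So any given vertex lies in $\Gamma(x,y)$ with probability at most $V/n$.

Let $\cE(x,y)$ be the event that $T_x$ and $T_y$ are distinct, and both have density at least $1/s$ in $\Lambda$.
Condition on $A = T_x$ and $B = T_y$. By (P2), \eqref{e:link} holds with probability at least $1/2$.
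When it does, glue along a lattice geodesic in $D$ from $A$ to $U$, together with one in $D'$ from $U$ to $B$.
This joins $A$ to $B$, and so produces an $(n/s, n/s)$-cut vertex in $\Gamma(x,y)$. The two geodesics have at most
$4bd$ edges in total. If we fix one geodesic for each pair of endpoints, there are at most $V^4$ choices for them.
By Lemma \ref{lem:glue}(i),
\begin{equation*}
  \Pr[\cE(x,y)] \le 2 V^4 g_{4bd} \sum_{v \in \Gamma(x,y)} \Pr[\text{$v$ is an $(n/s,n/s)$-cut vertex}].
\end{equation*}
We average over $x$ and $y$, and use Lemma \ref{lem:cut}(i) and \eqref{e:gl}. The probability that two trees have
density at least $1/s$ in $\Lambda$ is at most
\begin{equation*}
\begin{split}
  \frac{s^2}{n^2} \sum_{x, y \in \Lambda} \Pr[\cE(x,y)]
  &\le C s^2\, V^5 g_{4bd}\, d (1+\beta)\, s^{5/4} n^{-1/4} \\
  &\le d^{C_1 d} s^{9 + d/20 - d/4}.
\end{split}
\end{equation*}
Here $C_1$ depends only on $b$. We fix $\kappa = \max\{100, 20 C_1\}$, so that $d^{C_1 d} \le s^{d/20}$.
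For large $d$ the bound is then at most $s^{-200}/2$.

\emph{Step 5: existence.} Any two tiles of $\Lambda$ are joined by a chain. Summing \eqref{e:chain} over pairs
of tiles gives
\begin{equation*}
  \E \sum_T |T \cap \Lambda|^2 \ge \frac{1}{2} \Big( \frac{a}{4} \Big)^2 n^2 = 4 a_* n^2.
\end{equation*}
By Lemma \ref{lem:lc}(i), the trees of density at least $1/s$ cover at least $a_* n$ vertices of $\Lambda$,
except with probability at most $2e^{-cs} \le s^{-200}/2$. Together with Step 4, this completes the induction.
\end{proof}

It follows that \eqref{e:cone} holds for all $r \ge d$.

\subsection{Proof of the asymptotic formulas}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (i). Take nested $s$-cubes $Q_s$, $s \ge d$, and let $d \le s < s'$. Suppose $G$ contains $Q_{s'}$.
By Lemma \ref{lem:cubes}, with probability at least $1 - s^{-100}$ all of $Q_s, \dots, Q_{s'}$ are good.
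They then have the same giant, so $Q_s$ meets a tree with at least $a_* |Q_{s'}|$ vertices. On $\Z^d$ the last event
depends on finitely many edges, so its $\mu$-probability is also at least $1 - s^{-100}$. Letting $s' \to \infty$,
and then $s \to \infty$, proves (i).

We turn to (ii). Write $\mu = \lim_j \Pr_{G_j}$ and $\theta = \mu[\,|T_o| = \infty\,]$. We work in $G_j$, with an
$s$-cube $\Lambda$, and with a uniform vertex $v$ of $\Lambda$ that is independent of $F$. Below, $o(1)$ refers to letting
$j \to \infty$, then $s \to \infty$, and then $d \to \infty$. For random quantities it refers to convergence in
probability. Put $m = \lceil \exp(d^{2/3}) \rceil$, and call a tree \emph{small} if it has fewer than $m$ vertices.

By \eqref{e:cone}, with probability $1 - o(1)$ the cube $\Lambda$ and the tile of $v$ are good and have the same giant.
By Lemma \ref{lem:lattice}(ii), with probability $1 - o(1)$ the vertex $v$ is within distance $k$ of the part of this giant
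in its tile. It is also likely to be at distance more than $m$ from the boundary of $\Lambda$. Since
$d^{Ck} m^{-1/4} = o(1)$, Lemma \ref{lem:near}(i) with $m' = a_* |\Lambda|$ gives
\begin{equation}
\label{e:dichotomy}
  \Pr[ \text{$\Lambda$ is good, and $T_v$ is either its giant or small} ] = 1 - o(1).
\end{equation}
The size of the giant tends to infinity with $s$. Hence translation invariance and \eqref{e:dichotomy} yield
\begin{equation}
\label{e:theta}
\begin{split}
  \Pr[\text{$v$ is in the giant}] - o(1) \le \theta
  &\le \mu[\,|T_o| \ge m\,] \\
  &\le \Pr[\text{$v$ is in the giant}] + o(1).
\end{split}
\end{equation}
In particular, $\theta \ge a_* - o(1)$. Also, by Lemma \ref{lem:lattice}(i), a set $U$ with $|U| \le m$ spans at most
$C d^{2/3} |U|$ edges. Therefore
\begin{equation}
\label{e:sparse}
  \E \Big[ \frac{|\{ w \sim v : w \conn v \}|}{2d} ;\ |T_v| \le m \Big] = o(1).
\end{equation}

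Assume for now that $\lambda$ is bounded. Let $F^v$ be $F$ with the edges at $v$ removed, and let $N_1, N_2, \dots$ be the
numbers of neighbours of $v$ in its trees. Given $v$ and $F^v$, the vertex $v$ is joined to these trees independently,
to each by at most one edge, with probabilities
\begin{equation}
\label{e:attach}
  \frac{\beta N_i}{1 + \beta N_i}.
\end{equation}
Since $1 \le \prod_i (1 + \beta N_i) \le e^\lambda$, we draw three conclusions. The law of $F^v$ is within a factor
$e^{\lambda}$ of $\Pr_{G_j - \{v\}}$. The conditional probability of $F = F^v$ is at least $e^{-\lambda}$. Finally, $v$
is joined to the $i$-th tree and no other with conditional probability at least $\beta N_i e^{-\lambda}$.

By \eqref{e:dichotomy}, applied to the neighbours of $v$, with probability $1 - o(1)$ the cube $\Lambda$ is good, and all
but a fraction $o(1)$ of these neighbours lie in the giant or in small trees. By the second conclusion, the same holds for
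$F^v$. By the third conclusion and \eqref{e:sparse},
\begin{equation}
\label{e:squares}
  \E \sum_{i \text{ small}} \Big( \frac{N_i}{2d} \Big)^2 = o(1).
\end{equation}
Let $\xi$ be the fraction of the neighbours of $v$ that lie in the giant of $F^v$, with $\xi = 0$ if there is no giant.
We have shown that
\begin{equation*}
  \frac{1}{2d^2} \sum_{i < i'} N_i N_{i'} = 1 - \xi^2 + o(1), \qquad
  \frac{1}{d^4}\, \E \sum_{i < i'} N_i^2 N_{i'}^2 = o(1).
\end{equation*}
Apply Lemma \ref{lem:lc}(ii) in $G_j - \{v\}$, and use the first conclusion. We find that $\xi$ differs by $o(1)$ from a
quantity that depends only on $v$. Hence $\xi = \E[\xi \,|\, v] + o(1)$.

By \eqref{e:attach} and \eqref{e:squares}, only a fraction $o(1)$ of the neighbours lie in small trees of $F^v$ that are
joined to $v$ in $F$. So $\xi$ differs by $o(1)$ from the fraction of neighbours $w$ with $|T_w| \ge m$. For each $v$, the
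expectation of this fraction tends to $\mu[\,|T_o| \ge m\,]$ as $j \to \infty$. Thus \eqref{e:theta} gives $\xi = \theta + o(1)$.

If $v$ is joined to the giant of $F^v$, then $|T_v| \ge m$. If it is joined only to small trees, then it is not in the giant
of $F$. The remaining case has probability $o(1)$. So \eqref{e:theta} and \eqref{e:attach} give
\begin{equation*}
  \theta = \frac{\lambda \theta}{1 + \lambda \theta} + o(1).
\end{equation*}
As $\theta$ is bounded away from zero, this proves \eqref{e:density} for bounded $\lambda$. The probabilities \eqref{e:attach}
for the small trees have sum $\lambda(1 - \theta) + o(1) = 1 + o(1)$, and the sum of their squares is $o(1)$.
Hence the number of small trees joined to $v$ is asymptotically $\Poisson(1)$. Conditionally independently of this number, $v$ has one
edge to the giant with probability $1 - 1/\lambda + o(1)$. This proves \eqref{e:degree}.

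It remains to check that \eqref{e:density} is uniform for large $\lambda$. The forest has fewer than $|\Lambda|$ edges in
$\Lambda$. So by (P3), a uniform neighbour of $v$ lies in $T_v$ with probability at least $1 - 2/\lambda - o(1)$.
The estimates \eqref{e:theta} and \eqref{e:sparse} hold for all $\lambda \ge 1 + \eps$, and they give
$\theta \ge 1 - 2/\lambda - o(1)$. Thus the error in \eqref{e:density} is at most $1/\lambda + o(1)$. Together with the case
of bounded $\lambda$, this completes the proof.
\end{proof}

\end{document}
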